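\documentclass[11pt]{amsart}

\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gtwo}{\Gamma_2}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}[1]{\frac1{|#1|}\int_{#1}}

\title{Pointwise Potential Estimates for the Quadratic Hessian Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For admissible solutions of \(\sigma_2(D^2u)=f\) in any dimension, with \(f\) between two positive constants, we bound \(|D^2u(x)|\) by the exponential of the Riesz potential of \(|Df|\) at \(x\), and we show that H\"older continuity of \(f\) at a single point gives a \(C^{2,\alpha}\) expansion there.
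Both results come from one pointwise estimate, whose exponential form is optimal.
The proof combines a three-point maximum principle with a mean value inequality for the linearized operator whose constant is independent of the solution.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the pointwise second-order regularity of \(2\)-convex solutions of
\begin{equation}
 \sigma_2(D^2u)=f,\qquad 0<f_0\le f\le f_1,
\label{eq:pde}
\end{equation}
in dimension \(n\ge2\).
Smooth solutions are always taken on the branch
\[
 D^2u\in\Gtwo=\{A\in\operatorname{Sym}(n):\sigma_1(A)>0,\ \sigma_2(A)>0\}.
\]
For measurable \(f\), a \emph{solution} is a continuous \(2\)-convex function whose Hessian measure, in the sense of Trudinger--Wang \cite{TW}, is \(f\,dx\).
When \(f\) is continuous these are the admissible viscosity solutions.
We call \(u\) \emph{twice differentiable} at \(x\) if \(u(y)=P_x(y)+o(|y-x|^2)\) for a quadratic polynomial \(P_x\), and then write \(D^2u(x)=D^2P_x\).

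The regularity of \(f\) at a point will be measured by
\begin{equation}
 \omega(x,r)=\inf_{\phi\in BV(B_r(x))}
 \left\{\norm{f-\phi}_{L^\infty(B_r(x))}+\frac{|D\phi|(B_r(x))}{r^{n-1}}\right\},
 \qquad
 \mathbf W(x)=\int_0^1\omega(x,r)\,\frac{dr}r .
\label{eq:omega}
\end{equation}
Taking \(\phi\) constant bounds \(\mathbf W(x)\) by the Dini integral of \(f\) at \(x\).
Taking \(\phi=f\) bounds it by the Riesz potential of \(|Df|\).

\begin{theorem}\label{thm:main}
Let \(n\ge2\), let \(u\) be a bounded solution of \eqref{eq:pde} in \(B_2\), and let \(x\in B_1\).
If \(\mathbf W(x)<\infty\), then \(u\) is twice differentiable at \(x\) and
\begin{equation}
 |D^2u(x)|\le C\exp\big(C_*\mathbf W(x)\big),
\label{eq:main}
\end{equation}
where \(C_*=C_*(n,f_0,f_1)\) and \(C=C(n,f_0,f_1,\norm u_{L^\infty(B_2)})\).
Moreover:
\begin{enumerate}
\item[(i)] If \(f\in BV(B_2)\), then \(u\) is twice differentiable at every \(x\in B_1\) at which the following integral is finite, and
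\begin{equation}
 |D^2u(x)|\le C\exp\left(C_*\int_{B_1(x)}\frac{d|Df|(y)}{|x-y|^{n-1}}\right).
\label{eq:riesz}
\end{equation}
\item[(ii)] If \(0<\alpha<1\) and \(|f(y)-f(x)|\le K|y-x|^\alpha\) for one \(x\in B_1\) and all \(y\in B_2\), then
\[
 |u(y)-P_x(y)|\le C\big(n,\alpha,f_0,f_1,K,\norm u_{L^\infty(B_2)}\big)\,|y-x|^{2+\alpha}
 \qquad\text{for }y\in B_2.
\]
\end{enumerate}
\end{theorem}

Part (ii), used at every point, gives the interior \(C^{2,\alpha}\) theorem of Chen--Zhou--Zhu \cite{CZZ}.
Part (i) applies to right sides that need not be Dini continuous, or even continuous.

\begin{corollary}\label{cor:sobolev}
Let \(u\) be a solution of \eqref{eq:pde} in \(B_2\).
\begin{enumerate}
\item[(a)] If \(f\in W^{1,q}(B_2)\) with \(1<q\le n\), then \(u\) is twice differentiable outside a set of zero \(q\)-capacity, and so outside a set of Hausdorff dimension at most \(n-q\).
\item[(b)] If \(f\in W^{1,n}(B_2)\), then \(u\in W^{2,p}_{\rm loc}(B_2)\) for every \(p<\infty\).
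\item[(c)] If \(Df\) belongs to the Lorentz space \(L^{n,1}(B_2)\), then \(u\in C^2(B_2)\).
\end{enumerate}
\end{corollary}

For the Poisson equation, the \(L^\infty\) norm in \eqref{eq:omega} could be replaced by an \(L^p\) average.
For \eqref{eq:pde} this fails for every finite \(p\), but there is a substitute.
Write \(f_B\) for the mean of \(f\) over \(B\), and set
\[
 \omega_p(x,r)=\left(\avg{B_r(x)}|f-f_{B_r(x)}|^p\right)^{1/p}.
\]

\begin{theorem}\label{thm:mean}
Let \(u\) be a bounded solution of \eqref{eq:pde} in \(B_2\).
There are \(\eps_0(n,f_0,f_1)>0\) and \(p_0(n,f_0,f_1,\norm u_{L^\infty(B_2)})\) such that \(u\) is twice differentiable at every \(x\in B_1\) where
\begin{equation}
 \int_0^1\omega_p(x,r)\,\frac{dr}r\le\eps_0\,p
 \qquad\text{for some }p\in[p_0,\infty).
\label{eq:mean}
\end{equation}
If \(\omega_1(x,r)\le\vartheta(r)\) for all \(B_r(x)\subset B_2\), where \(\vartheta\) is nondecreasing and \(\int_0^1\vartheta(r)\,dr/r<\infty\), then \(u\in C^2(B_2)\).
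\end{theorem}

These results are sharp in the following respects; see Section~\ref{sec:sharp}.
The exponential in \eqref{eq:main} and \eqref{eq:riesz} cannot be replaced by a function of subexponential growth.
Every set of zero \(q\)-capacity lies in an exceptional set of Corollary~\ref{cor:sobolev}(a).
Condition \eqref{eq:mean} is insufficient if \(\eps_0\) is replaced by a large constant.
We do not determine the best values of \(C_*\) and \(\eps_0\).

In the plane, \eqref{eq:pde} is the Monge--Amp\`ere equation.
There the Hessian estimate is due to Heinz \cite{Heinz}, and H\"older and Dini right sides are covered by Caffarelli \cite{Caf90} and Jian--Wang \cite{JW}.
For constant \(f\), the Hessian estimate was proved by Warren--Yuan \cite{WY} when \(n=3\) and by Shankar--Yuan \cite{SY25} when \(n=4\).
In general dimensions it was first known under convexity-type assumptions, as in \cite{GQ,SY20}.
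Convex solutions with Lipschitz and H\"older right sides were treated in \cite{CJTZ} and \cite{ZZ}.

The work nearest to ours needs no convexity.
Li--Wu \cite{LW} proved the Hessian estimate in every dimension, and Chen--Zhou--Zhu \cite{CZZ} reached \(f\in C^\alpha\).
Hung--Liu--Trudinger \cite{HLT} introduced a three-point maximum principle and obtained the estimate for Dini continuous \(f\), which they allow to depend on \(u\) and \(Du\) as well.
All of these results use a modulus of continuity of \(f\) on a whole ball.
Below the \(C^2\) level, Lyu \cite{Lyu1} proved \(W^{2,p}\) estimates for continuous \(f\), and Lyu \cite{Lyu2} and He \cite{He} proved \(C^{1,\alpha}\) estimates for measurable \(f\).
Potential estimates for Hessian equations are known for \(u\) \cite{Lab} and for \(Du\) \cite{He,LMZ}, and we are not aware of an earlier one for \(D^2u\).
Estimate \eqref{eq:riesz} is a second-order counterpart of the gradient bounds of Kuusi--Mingione \cite{KuM}, and Corollary~\ref{cor:sobolev}(c) is a version of Stein's theorem \cite{Stein}.

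The main difficulty is the loss of ellipticity.
Where \(D^2u\) has a single large eigenvalue \(M\), the natural neighborhoods of a point are slabs of width \(r\) and thickness \(r/M\).
A perturbation argument on Euclidean balls loses powers of \(M\), whereas \eqref{eq:main} requires that \(M\) grow only by a factor of about \(1+C\omega\) from one scale to the next.
For \(n\ge3\) there is no affine invariance with which to normalize the slabs.
A second difficulty is that \(D^2u\) may be unbounded in every neighborhood of \(x\), so that supremum norms alone do not depend linearly on \(\omega\).

The proof has two parts.
Let \(L=(\Delta u\,\delta_{ij}-u_{ij})\partial_{ij}\) be the linearized operator.
From an inequality of Serre \cite{Serre} we deduce that nonnegative subsolutions of \(L\) satisfy
\[
 v(0)\le C(n,f_0)\,r^{-n}\int_{B_r}v\,\Delta u .
\]
We then consider the amount by which second differences of \(u\), on chords of length at most \(r/M\) in a fixed direction, exceed those of a parabola of opening \(M\).
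This defect is a subsolution of \(L\) up to a source, and the part of the source that comes from \(D\phi\) has mass \(O(\omega r^n/M)\).
After subtracting the potential of that source, we use the mean value inequality to bound the defect and the three-point maximum principle to reduce it by a fixed factor.
The three-point function, its reflected variation, and the logarithmic profile in Lemma~\ref{lem:coarse} come from \cite{HLT}.
The scheme of raising a level from scale to scale follows Kilpel\"ainen--Mal\'y \cite{KM}.

Section~\ref{sec:mv} proves the mean value inequality, and Section~\ref{sec:defect} the decay of the defect.
Section~\ref{sec:end} iterates this decay, proves the results stated above, and gives the examples.

\section{From the divergence structure to a mean value inequality}
\label{sec:mv}

A solution in two variables is also a solution in three, and adding a variable increases \(\omega\) and \(\omega_p\) by at most an absolute factor.
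We therefore assume \(n\ge3\) until Section~\ref{sec:sharp}.
A constant is \emph{universal} if it depends only on \(n,f_0,f_1\).
From now on \(c\) and \(C\) are positive and universal unless stated otherwise.

For symmetric matrices let \(\langle A,B\rangle=\tr(AB)\), \(|A|^2=\langle A,A\rangle\), \(A_{ee}=Ae\cdot e\), and
\[
 S(A)=(\tr A)I-A.
\]
Since \(2\sigma_2(A)=(\tr A)^2-|A|^2\), the cone \(\Gtwo\) is \(\{\tr A>|A|\}\).
It is convex and stable under addition of nonnegative matrices, and \(\sqrt{\sigma_2}\) is concave and monotone on it.

\begin{lemma}\label{lem:algebra}
If \(A\in\Gtwo\) and \(B\in\overline\Gtwo\), then
\begin{equation}
 \langle S(A),B\rangle=\langle S(B),A\rangle
 \ge\max\left\{2\sqrt{\sigma_2(A)\sigma_2(B)},\ \sigma_2(A)\frac{\tr B}{\tr A}\right\}.
\label{eq:pairing}
\end{equation}
Furthermore,
\begin{equation}
 \frac{\sigma_2(A)}{\tr A}\,I\le S(A)\le2(\tr A)I,
\label{eq:ellipticity}
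\end{equation}
and at least \(n-1\) eigenvalues of \(S(A)\) exceed \(\frac14\tr A\).
\end{lemma}

\begin{proof}
We have \(\langle S(A),B\rangle\ge\tr A\tr B-|A||B|\).
The first bound in \eqref{eq:pairing} follows from \((ab-a'b')^2\ge(a^2-a'^2)(b^2-b'^2)\).
The second follows from \(|B|\le\tr B\) and \(\tr A-|A|\ge\sigma_2(A)/\tr A\).
The last inequality also gives \eqref{eq:ellipticity}.
Finally, at most one eigenvalue of \(A\) exceeds \(|A|/\sqrt2\).
\end{proof}

For a smooth solution \(u\), write \(S=S(D^2u)\) and \(L=S^{ij}\partial_{ij}\).
Since \(\partial_iS^{ij}=0\), this operator is also in divergence form.
Note that
\[
 Lu=2f,\qquad L|x|^2=2(n-1)\Delta u,\qquad \Delta u\ge\sqrt{2f_0}.
\]
The goal of this section is the next estimate, in which no norm of \(u\) enters the constant.

\begin{proposition}\label{prop:mv}
Let \(u\) be a smooth solution on \(\overline B_r\), and let \(v\ge0\) be a Lipschitz function with \(Lv\ge0\) weakly in \(B_r\).
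Then
\[
 v(0)\le C(n,f_0)\,r^{-n}\int_{B_r}v\,\Delta u .
\]
\end{proposition}

For \(n=3\) and constant \(f\), this follows from the mean value inequality on the minimal gradient graph used in \cite{WY}.
Mooney \cite{Mooney} proved a related estimate in all dimensions, with a constant depending on \(\norm{\Delta u}_{L^p}\), \(p>2\).

\subsection{A weighted Sobolev inequality}

Serre's inequality \cite{Serre} states that a compactly supported Lipschitz field \(T\) of nonnegative symmetric matrices on \(\mathbb R^n\) satisfies
\begin{equation}
 \left(\int(\det T)^{\frac1{n-1}}\right)^{\frac{n-1}n}\le C(n)\int|\operatorname{div}T|,
\label{eq:serre}
\end{equation}
where the divergence is taken row by row.

\begin{lemma}\label{lem:sobolev}
If \(u\) is a smooth solution in a ball and \(\zeta\) is Lipschitz with compact support in that ball, then
\[
 \left(\int|\zeta|^{\frac{2n}{n-2}}\Delta u\right)^{\frac{n-2}n}
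 \le C(n,f_0)\int S^{ij}\zeta_i\zeta_j .
\]
\end{lemma}

\begin{proof}
Let \(h=|\zeta|^{2(n-1)/(n-2)}\) and \(T=h\,(S+I)\).
Lemma~\ref{lem:algebra} gives
\[
 \det(S+I)\ge(\Delta u/4)^{n-1},
 \qquad
 |SDh|^2+|Dh|^2\le(2+f_0^{-1})\,\Delta u\,S^{ij}h_ih_j .
\]
Since \(\operatorname{div}T=(S+I)Dh\), inequality \eqref{eq:serre} becomes
\[
 \left(\int|\zeta|^{\frac{2n}{n-2}}\Delta u\right)^{\frac{n-1}n}
 \le C\int|\zeta|^{\frac n{n-2}}(\Delta u)^{1/2}\,(S^{ij}\zeta_i\zeta_j)^{1/2}.
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mv}]
We use Moser's iteration for the measure \(d\mu=\Delta u\,dx\).
For \(p\ge1\) the function \(v^p\) is a subsolution.
Testing with \(\zeta^2v^p\), where \(\zeta\) is a cutoff, gives
\[
 \int S^{ij}(\zeta v^p)_i(\zeta v^p)_j\le\int v^{2p}S^{ij}\zeta_i\zeta_j\le2\int v^{2p}|D\zeta|^2\,d\mu .
\]
With \(\kappa=n/(n-2)\) and \(\rho<R\le r\), Lemma~\ref{lem:sobolev} yields
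\[
 \norm v_{L^{2p\kappa}(B_\rho,\mu)}\le\left(\frac C{R-\rho}\right)^{1/p}\norm v_{L^{2p}(B_R,\mu)}.
\]
Iterate with \(p=\kappa^j\), \(j\ge0\).
As \(\sum\kappa^{-j}=n/2\), we obtain
\[
 \sup_{B_\rho}v\le\frac C{(R-\rho)^{n/2}}\norm v_{L^2(B_R,\mu)}
 \le2^{-n-1}\sup_{B_R}v+\frac C{(R-\rho)^n}\int_{B_r}v\,d\mu .
\]
Apply this to consecutive radii in the sequence \((1-2^{-j})r\), \(j\ge1\), and sum the resulting geometric series.
\end{proof}

\subsection{Two Dirichlet problems}

\begin{lemma}\label{lem:linear}
Let \(u\) be a smooth solution on \(\overline B_1\), and let \(F\ge0\) be Lipschitz.
The solution \(\psi\in C^2(\overline B_1)\) of \(L\psi=-F\), \(\psi|_{\partial B_1}=0\), is nonnegative and satisfies
\[
 \int_{B_1}\psi\,\Delta u\le\frac14\int_{B_1}F .
\]
If also \(F\le K\Delta u\), then \(\psi\le K\rho^2+C\rho^{-n}\int_{B_1}F\) in \(B_{1/2}\) for every \(\rho\in(0,\frac12]\).
\end{lemma}

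\begin{proof}
The maximum principle gives \(\psi\ge0\).
Two integrations by parts give
\[
 2(n-1)\int_{B_1}\psi\,\Delta u=\int_{B_1}(1-|x|^2)F .
\]
For \(x_0\in B_{1/2}\), the function \((\psi+K|x-x_0|^2-K\rho^2)_+\) is a subsolution which lies below \(\psi\) in \(B_\rho(x_0)\).
Proposition~\ref{prop:mv} on that ball proves the last assertion.
\end{proof}

\begin{lemma}\label{lem:stability}
For measurable \(f\) with values in \([f_0,f_1]\) and continuous data on \(\partial B_r\), the Dirichlet problem for \eqref{eq:pde} has a unique solution \(u\in C(\overline B_r)\).
If smooth \(f^{(j)}\) with values in \([f_0,f_1]\) converge to \(f\) in \(L^1\), and smooth boundary data converge uniformly to the given data, then the corresponding smooth solutions converge uniformly to \(u\).
If \(v\) has the same boundary values as \(u\) and right side \(\tilde f\), with \(f_0\le\tilde f\le f_1\), then
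\begin{equation}
 \sup_{B_r}|u-v|\le Cr^2\left(\avg{B_r}|f-\tilde f|^n\right)^{1/n},
 \qquad
 \int_{B_r}|u-v|\le Cr^2\int_{B_r}|f-\tilde f| .
\label{eq:stability}
\end{equation}
\end{lemma}

\begin{proof}
For smooth data there is a solution in \(C^\infty(\overline B_r)\) by \cite{CNS}.
The mean of two smooth solutions \(u,v\) is admissible and has \(\sigma_2\ge f_0\).
Its linearized operator \(\bar L\) satisfies \(\bar L(u-v)=f-\tilde f\), and the determinant of its coefficients is at least \(c(n,f_0)\) by Lemma~\ref{lem:algebra}.
The Aleksandrov maximum principle \cite[Theorem~9.1]{GT} gives the first estimate in \eqref{eq:stability}, with \(\sup_{\partial B_r}|u-v|\) added if the boundary values differ.
For equal boundary values, \(|u-v|\le\psi\), where \(\bar L\psi=-|f-\tilde f|\) and \(\psi|_{\partial B_r}=0\).
The integral bound of Lemma~\ref{lem:linear} then gives the second estimate.

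It follows that the approximating solutions form a Cauchy sequence in \(C(\overline B_r)\).
Hessian measures are weakly continuous under uniform convergence and obey the comparison principle \cite{TW}.
Hence the limit is the unique solution, and \eqref{eq:stability} passes to the limit.
\end{proof}

\section{The chord defect and its decay estimates}
\label{sec:defect}

Throughout this section \(u\) is a smooth solution.
For a unit vector \(e\) and \(s,t>0\), put
\[
 y=x-se,\qquad z=x+te,\qquad d=s+t,\qquad \ell=\frac{st}d\le\frac d4,
\]
and
\[
 \delta u(x,e,s,t)=\frac td\,u(y)+\frac sd\,u(z)-u(x).
\]
Both \(\delta u\) and \(\ell\) extend continuously by zero to \(st=0\).
For \(M\ge8\) and \(r>0\), the \emph{chord defect} in the direction \(e\) is
\[
 w(x)=\max\{\delta u(x,e,s,t)-Mst:\ s,t\ge0,\ s+t\le r/M\}\ge0 .
\]
Let \(\eps\in(0,\frac12)\) be a universal constant, to be fixed in Section~\ref{sec:fine}.
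We say that \(u\) has property \(H(M,\eta,r)\) if, for every \(e\),
\begin{equation}
 \sup_{B_r}w\le\frac{\eps^2r^2}M,
 \qquad
 \int_{B_r}\Big(w-\frac{\eta r^2}M\Big)_+\Delta u\le\frac{\eta r^{n+2}}M .
\label{eq:H}
\end{equation}
We say that \(u\) has property \(H^*(M,\eta,r)\) if \(\sup_{B_r}w\le\eta r^2/M\) for every \(e\).
Both properties persist when \(\eta\) increases, and \(H^*\) implies \(H\) when \(\eta\le\eps^2\).
The rescaling \(r^{-2}u(rx)\) reduces them to \(r=1\).

\begin{proposition}\label{prop:step}
There are universal constants \(\eps\), \(\eta_*\in(0,\eps^2]\), \(N\ge1\) and \(C_0\le1/\eta_*\) such that the following holds.
Let \(u\) be a smooth solution on \(\overline B_{2r}\) with property \(H(M,\eta,r)\), where \(\eta>0\).
\begin{enumerate}
\item[(a)] The solution has property \(H^*(NM,\eta_*/2,r/2)\).
\item[(b)] If some \(\phi\in C^\infty(\overline B_{2r})\) satisfies
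\[
 \norm{f-\phi}_{L^\infty(B_{2r})}+r^{1-n}\int_{B_{2r}}|D\phi|\le\omega\le\eta\le\eta_*,
\]
then \(u\) has property \(H\big((1+C_0\eta)M,\ \eta/4+2^{n+3}\omega,\ r/2\big)\).
If \(\phi\) is constant, then \(u\) has property \(H^*\big((1+C_0\eta)M,\ \eta/4,\ r/2\big)\).
\end{enumerate}
\end{proposition}

We first record what holds at a maximum point of the three-point function, and then prove the two parts in turn.
Fix a smooth nondecreasing function \(\chi\) with \(\chi=0\) on \([0,\frac12]\) and \(\chi=1\) on \([\frac34,\infty)\).

\subsection{Maximum points and averages}

The variations in the next lemma are those of \cite[Section~2]{HLT}, written for a general penalty.

\begin{lemma}\label{lem:three}
Let \(Z=\delta u-\Phi(x,\ell,d)\), with \(\Phi\) of class \(C^2\).
At a point with \(s,t>0\), set
\[
 A=D^2u(x),\qquad B=\frac td\,D^2u(y)+\frac sd\,D^2u(z),\qquad R=I-2e\otimes e,
\]
\[
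 \gamma=4\left[\frac{\Phi_\ell}d-\frac{\Phi_d}\ell-\Big(1-\frac{4\ell}d\Big)\Phi_{\ell\ell}\right].
\]
\begin{enumerate}
\item[(i)] Suppose that \(\Phi=k(x)+\varphi(\ell,d)\) and that the point is a local maximum of \(Z\) with \(e\) and \(d\) fixed. Then
\[
 P:=A+D^2k-B\ge0,\qquad
 (A+D^2k)_{ee}\ge\frac{2\varphi_\ell}d-\Big(1-\frac{4\ell}d\Big)\varphi_{\ell\ell}.
\]
\item[(ii)] If in (i) it is a local maximum with only \(e\) fixed, then also \(P_{ee}\ge\gamma\).
\item[(iii)] For general \(\Phi\), at a local maximum in all variables, every \(\xi\in\mathbb R^n\) satisfies
\[
 A\xi\cdot\xi\ge\big(RBR+\gamma\,e\otimes e-D_x^2\Phi\big)\xi\cdot\xi-4|D_x\Phi_\ell|\,|\xi\cdot e|\,|\xi| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Translating the three points together gives \(P\ge0\).
Next move \(x\) along the chord at unit speed, keeping \(y\) and \(z\) fixed.
The first two terms of \(\delta u\) change linearly, while \(\dot\ell=(t-s)/d\) and \(\ddot\ell=-2/d\).
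Since \((t-s)^2/d^2=1-4\ell/d\), this proves (i).

If \(d\) is free, the first variation under dilations of \((s,t)\) gives
\[
 u_e(z)-u_e(y)=\Phi_\ell+\frac d\ell\,\Phi_d .
\]
If \(e\) is free as well, the first variation in \(e\) shows that \(Du(z)-Du(y)\) is parallel to \(e\).
Write \(\xi_e=\xi\cdot e\), and move the points to \(x+\tau\xi\), \(y+\tau R\xi\), \(z+\tau R\xi\).
They stay collinear, with the same \(e\) and \(d\), and \((s,t)\) becomes \((s+2\tau\xi_e,t-2\tau\xi_e)\).
At \(\tau=0\),
\begin{align*}
 \partial_\tau^2\,\delta u&=(RBR-A)\xi\cdot\xi+\frac{4\xi_e}d\,\big(Du(z)-Du(y)\big)\cdot R\xi,\\
 \partial_\tau^2\,\Phi&=D_x^2\Phi\,\xi\cdot\xi+\frac{4(t-s)}d\,\xi_e\,D_x\Phi_\ell\cdot\xi
 +\Big[4\Big(1-\frac{4\ell}d\Big)\Phi_{\ell\ell}-\frac8d\,\Phi_\ell\Big]\xi_e^2 .
\end{align*}
If \(\xi=e\), or if \(Du(z)-Du(y)\) is parallel to \(e\), the last term of the first line equals \(-4(\Phi_\ell/d+\Phi_d/\ell)\xi_e^2\).
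Thus \(\partial_\tau^2Z\le0\) gives (ii) and (iii).
\end{proof}

By concavity, the matrix \(B\) in this lemma satisfies
\begin{equation}
 B\in\Gtwo,\qquad \sigma_2(B)\ge\min\{f(y),f(z)\}.
\label{eq:B}
\end{equation}
As in \cite{CZZ}, we also use the fact that averages of \(u\) are subsolutions.
Let \(u_\rho=u*\varrho_\rho\), where \(\varrho_\rho\) is a standard nonnegative radial mollifier supported in \(\overline B_\rho\).

\begin{lemma}\label{lem:average}
If \(u\) has property \(H(M,\eta,1)\) and \(\rho=\eps/M\), then in \(B_1\)
\[
 0\le u_\rho-u\le\frac{2\eps^2}M,\qquad
 |D^2u_\rho|\le CM,\qquad
 L(u_\rho-u)\ge c\,\frac{\Delta u}M-2f_1 .
\]
Here \(c\) and \(C\) do not depend on \(\eps\).
\end{lemma}

\begin{proof}
For \(s=t\le\rho\), the first condition in \eqref{eq:H} gives \(\delta u\le2\eps^2/M\).
Since \(u\) is subharmonic, the means of \(u(x+\cdot)-u(x)\) over spheres of radius at most \(\rho\) lie in \([0,2\eps^2/M]\).
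Integrating against the radial functions \(\varrho_\rho\) and \(\Delta\varrho_\rho\) gives the first estimate and \(\Delta u_\rho\le C\rho^{-2}\eps^2/M=CM\).
By concavity, \(D^2u_\rho\in\Gtwo\) and \(\sigma_2(D^2u_\rho)\ge f_0\).
Hence \(|D^2u_\rho|\le\Delta u_\rho\), and \eqref{eq:pairing} gives \(Lu_\rho\ge f_0\Delta u/\Delta u_\rho\).
\end{proof}

\subsection{A step with bounded right side}

This subsection uses only \(f_0\le f\le f_1\).
Its estimates amount to \(C^1\) regularity, which is known in a stronger form \cite{He,Lyu2}.
We give the proofs because we need the linear dependence on \(M\).

\begin{lemma}\label{lem:rank-one}
Let \(A,B\in\Gtwo\) and \(T=\tr B-B_{ee}\).
Suppose that \(A\ge B+a\,e\otimes e-bI\), where \(a\ge B_{ee}\) and \(0\le4nb\le\min\{a,T\}\).
Then \(\sigma_2(A)\ge aT/4\).
\end{lemma}

\begin{proof}
The matrix \(B+a\,e\otimes e-bI\) has positive trace, and its \(\sigma_2\) is at least
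\[
 \sigma_2(B)+aT-nb\,(T+B_{ee}+a)\ge\sigma_2(B)+aT/4>0 .
\]
It therefore lies in \(\Gtwo\), and monotonicity applies.
\end{proof}

\begin{lemma}\label{lem:lip}
A smooth solution on \(\overline B_r\) satisfies \(|Du(0)|\le C\big(r^{-1}\sup_{B_r}|u|+r\big)\).
\end{lemma}

\begin{proof}
We use the two-point method of Ishii--Lions \cite{IL}.
Let \(r=1\), \(K_0=8\sup|u|\), and \(K=4nK_0+\sqrt{f_1}\).
It suffices to show that
\[
 u(y)-u(x)-K\big(2|y-x|-|y-x|^2\big)-K_0|x|^2\le0
 \qquad\text{for }|x|\le\tfrac12,\ |y-x|\le\tfrac12 .
\]
A positive maximum would be interior, with \(y\ne x\).
Put \(e=(y-x)/|y-x|\) and \(R=I-2e\otimes e\).
Moving \(y\) along \(e\) gives \(u_{ee}(y)\le-2K\), so that \(\Delta u(y)-u_{ee}(y)\ge2K\).
The variation \((x+\tau\xi,y+\tau R\xi)\) gives
\[
 D^2u(x)\ge R\,D^2u(y)R+8K\,e\otimes e-2K_0I .
\]
Lemma~\ref{lem:rank-one} now yields \(f_1\ge4K^2\), which is false.
\end{proof}

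\begin{lemma}\label{lem:coarse}
Given \(K\ge1\) and \(\eta\in(0,1)\), there is \(N_0=N_0(n,f_0,f_1,K,\eta)\ge8\) with the following property.
If \(u\) is a smooth solution on \(\overline B_1\), \(M\ge1\), and
\[
 \delta u\le\ell\,(Md+K)\qquad\text{for }|x|\le\tfrac34,\ d\le\tfrac18\text{ and all }e,
\]
then \(u\) has property \(H^*(N_0M,\eta,\frac12)\).
\end{lemma}

\begin{proof}
Let \(\kappa=\sqrt\eta\).
For a small \(\theta\in(0,\frac18)\), put \(N_1=e^{K/\theta}/\theta\) and
\[
 Q(x,d)=Md+\kappa+\theta\log(1+N_1Md)+K\chi(|x|).
\]
Suppose that \(Z=\delta u-\ell Q\) has a positive maximum \(Z_0\) over all chords with \(|x|\le\frac34\) and \(d\le\frac18\).
By the hypothesis, at this maximum \(s,t>0\), \(|x|<\frac34\), and \(\theta\log(1+N_1Md)<K\).
Thus \(d\le Md\le\theta\), and the maximum is interior.

As a function of \(t\) alone, \(\frac ds(Z-Z_0)\) has a maximum there, and it differs from \(u(z)-tQ\) by an affine function.
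Hence \(u_{ee}(z)\le2Q_d+tQ_{dd}\le4\theta/d\).
The same holds at \(y\), so \(B_{ee}\le4\theta/d\).
Let \(T=\tr B-B_{ee}>0\).
Since \(f_0\le\sigma_2(B)\le B_{ee}T+T^2/2\) and \(\theta/d\ge1\), we get
\[
 T\ge cd/\theta .
\]
For \(\Phi=\ell Q\), concavity of the logarithm gives \(\gamma=4(Q/d-Q_d)\ge4\kappa/d\).
By Lemma~\ref{lem:three}(iii) and Young's inequality,
\[
 A\ge RBR+\frac{2\kappa}d\,e\otimes e-C(n,K,\kappa)\,d\,I .
\]
For small \(\theta\), Lemma~\ref{lem:rank-one} applies to \(RBR\) and gives \(f_1\ge c\kappa/\theta\).
This is a contradiction once \(\theta\) is small in terms of \(n,f_0,f_1,K,\eta\).

Therefore \(Z\le0\).
For \(|x|\le\frac12\) and \(d\le\frac18\), using \(4\ell^2\le\ell d=st\), we conclude that
\[
 \delta u\le N_1Mst+\kappa\ell\le2N_1Mst+\frac\eta{16N_1M}.
\]
Take \(N_0=2N_1\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}(a)]
The argument works for any choice of \(\eps\) and \(\eta_*\).
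Let \(r=1\), let \(u_\rho\) be as in Lemma~\ref{lem:average}, and let \(x_0\in\overline B_{7/8}\).
On \(B_{1/M}(x_0)\), the function \(u\) differs from the tangent plane of \(u_\rho\) at \(x_0\) by at most \(C/M\).
Lemma~\ref{lem:lip}, applied to this difference, gives \(|Du(x_0)-Du_\rho(x_0)|\le C\).
So every chord in \(\overline B_{7/8}\) satisfies
\[
 \delta u=\delta u_\rho+\delta(u-u_\rho)\le\ell\,(CMd+C).
\]
Apply Lemma~\ref{lem:coarse} with \(CM\) and \(\eta_*/2\) in place of \(M\) and \(\eta\).
\end{proof}

\subsection{A step with small oscillation}
\label{sec:fine}

We now keep the direction fixed.
This allows the oscillation of \(\phi\) along chords to be integrated by Fubini's theorem.

\begin{proof}[Proof of Proposition~\ref{prop:step}(b)]
Let \(r=1\), fix \(e\), and let \(w\) be the chord defect.
On \(\overline B_1\) define
\[
 m=\frac{\Delta u}M,\qquad
 \mathcal O(x)=\int_{-1/M}^{1/M}|D\phi(x+\tau e)|\,d\tau,\qquad
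 F=2\min\{\mathcal O,\,2f_1m\}.
\]
Then \(F\) is Lipschitz and \(\int_{B_1}F\le4\omega/M\).
Let \(L\psi=-F\) in \(B_1\), with \(\psi=0\) on \(\partial B_1\).
For \(\eta_*\le2^{-n-2}\), Lemma~\ref{lem:linear} with \(\rho=\eta^{1/(n+2)}\) gives
\begin{equation}
 \psi\ge0,\qquad
 \int_{B_1}\psi\,\Delta u\le\frac\omega M,\qquad
 \sup_{B_{1/2}}\psi\le\frac{C\eta^{2/(n+2)}}M .
\label{eq:psi}
\end{equation}

We begin with an inequality at maximum points.
Consider the situation of Lemma~\ref{lem:three}(i), with \(x\in B_1\), \(d\le1/M\), and
\[
 \varphi=M\ell d+\varphi_1(\ell)+\varphi_2(d),\qquad \varphi_1'\ge0,\quad\varphi_1''\le0 .
\]
The matrix \(A+D^2k=B+P\) lies in \(\Gtwo\), so its trace is at least \((A+D^2k)_{ee}\ge2M\).
Also
\[
 Lk+2f=\langle S(A),B+P\rangle .
\]
By \eqref{eq:pairing}, the right side is at least \(2f/m\).
Hence
\begin{equation}
 Lk\ge2f_0\qquad\text{if }m\le\tfrac12 .
\label{eq:low}
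\end{equation}
We may instead apply \eqref{eq:pairing} to \(B\) and \(P\) separately.
With \(f_-=\min\{f(y),f(z)\}\) and \eqref{eq:B}, this gives
\[
 Lk\ge-2\,(f(x)-f_-)_++\frac{f_0P_{ee}}{Mm}.
\]
Since \((f(x)-f_-)_+\le2\omega+\min\{\mathcal O(x),f_1\}\), it follows that
\begin{equation}
 Lk\ge-F-8\omega m+\frac{f_0P_{ee}}{Mm}\qquad\text{if }m\ge\tfrac12 .
\label{eq:high}
\end{equation}
In both cases \(Lk\ge-F-8\omega m\).

Next we turn the integral bound in \eqref{eq:H} into a pointwise bound.
Suppose that a \(C^2\) function \(k\) touches \(w\) from above at a point where \(w>0\).
A maximizing chord has \(s,t>0\), and the previous paragraph applies with \(\varphi=M\ell d\).
This is so even when \(d=1/M\), because \(d\) was not varied.
As \(L|x|^2\ge4Mm\), the function
\[
 v=\Big(w-\psi-\frac\eta M-\frac{2\omega}M\,(1-|x|^2)\Big)_+
\]
satisfies \(Lv\ge0\) in the viscosity sense.
It is also Lipschitz and semiconvex, being a maximum of functions bounded in \(C^2\).
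So \(Lv\ge0\) almost everywhere, the singular part of \(D^2v\) is nonnegative, and \(Lv\ge0\) weakly.
Proposition~\ref{prop:mv} and \eqref{eq:H} give \(v\le C\eta/M\) on \(\overline B_{3/4}\).
Thus, for a universal \(C_1\ge16\) independent of \(\eps\),
\begin{equation}
 w\le\psi+\frac{C_1\eta}M\qquad\text{on }\overline B_{3/4}.
\label{eq:pointwise}
\end{equation}

It remains to replace \(C_1\) by a small constant.
We need a cutoff whose image under \(L\) has a favorable sign where \(m\) is large.
With \(u_\rho\) from Lemma~\ref{lem:average}, set
\[
 V(x)=\chi(|x|)+C_2\big(2\eps^2-M(u_\rho-u)\big).
\]
Since \(L\chi(|x|)\le CMm\), that lemma provides \(C_2\) and \(C_3\), independent of \(\eps\), such that
\begin{equation}
 \chi(|x|)\le V\le\chi(|x|)+2C_2\eps^2,\qquad LV\le M(C_3-m).
\label{eq:V}
\end{equation}
Fix \(\eps\) so that \(C_1(1+2C_2)\eps^2\le\frac1{32}\).
We claim that, for a large universal \(\Lambda\),
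\[
 Z=\delta u-M\ell d-\psi(x)-\frac{C_1\eta}M\Big(\sqrt{\Lambda M\ell}+\chi(Md)+V(x)\Big)\le0
\]
whenever \(|x|\le\frac34\) and \(d\le1/M\).

Otherwise \(Z\) has a positive maximum, at which \(s,t>0\).
By \eqref{eq:pointwise}, at that point \(|x|<\frac34\), \(Md<\frac34\), and \(\Lambda M\ell<1\).
So Lemma~\ref{lem:three}(ii) applies with \(k=\psi+C_1\eta V/M\).
The expression \(\gamma\) is linear in \(\Phi\), vanishes for \(\ell d\), and equals \((1-2\ell/d)\ell^{-3/2}\) for \(\sqrt\ell\).
Therefore, if \(\Lambda\ge16\sup\chi'\),
\[
 P_{ee}\ge\frac{C_1\eta}M\left(\frac{\sqrt{\Lambda M}}{2\ell^{3/2}}-\frac{4M\sup\chi'}\ell\right)
 \ge\frac{C_1\eta\Lambda}{4\ell}\ge\frac14C_1\eta\Lambda^2M .
\]
On the other hand, \eqref{eq:V} gives \(Lk\le-F+C_1\eta(C_3-m)\).
If \(m\le\frac12\), this contradicts \eqref{eq:low}, provided \(C_1C_3\eta_*<2f_0\).
If \(m\ge\frac12\), we combine it with \eqref{eq:high} and \(8\omega\le C_1\eta/2\) to get
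\[
 C_3\ge\frac{f_0\Lambda^2}{4m}+\frac m2\ge\Lambda\sqrt{f_0/2}.
\]
This fails for large \(\Lambda\), which proves the claim.

Put \(C_0=C_1\eps^{-6}\Lambda^2\) and \(M'=(1+C_0\eta)M\), and require \(C_0\eta_*\le1\), so that \(M'\le2M\).
Let \(w'\) be the chord defect for \(M'\) and the radius \(\frac12\).
It involves only chords with \(Md\le\frac12\).
The claim, the inequalities \(\sqrt a\le\eps^2+\eps^{-6}a^2\) and \(\ell^2\le st\), and the choice of \(\eps\) give
\[
 w'\le\psi+\frac\eta{32M}\le\psi+\frac\eta4\cdot\frac{(1/2)^2}{M'}\qquad\text{in }B_{1/2}.
\]
By \eqref{eq:psi}, the integral condition in \eqref{eq:H} holds for the parameters \((M',\eta/4+2^{n+3}\omega,\frac12)\).
The supremum condition holds too if \(\eta_*\) is small.
When \(\phi\) is constant we have \(\psi=0\), which gives the last assertion.
\end{proof}

\section{Conclusion of the proofs}
\label{sec:end}

We translate the point \(x\) of Theorems~\ref{thm:main} and~\ref{thm:mean} to the origin, so that \(u\) is a bounded solution in \(B_1\), and we set \(r_k=2^{-k-3}\).
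Iterating Proposition~\ref{prop:step} gives quadratic growth.
Comparison with constant right sides then produces the Taylor polynomial.

\subsection{The quadratic growth bound}

\begin{proposition}\label{prop:growth}
If \(\mathbf W(0)<\infty\), then
\begin{equation}
 \inf_{l\text{ affine}}\ \sup_{B_{r_k}}|u-l|\le Kr_k^2\qquad\text{for all }k\ge0,
\label{eq:growth}
\end{equation}
with \(K=C(n,f_0,f_1,\norm u_{L^\infty})\exp(C_*\mathbf W(0))\) and \(C_*\) universal.
For suitable \(\eps_0\) and \(p_0\), condition \eqref{eq:mean} at the origin implies \eqref{eq:growth} with \(K=C2^{p/n}\).
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:stability}, \(u\) is the uniform limit on \(\overline B_{1/2}\) of smooth solutions \(u^{(j)}\) with right sides \(f^{(j)}=f*\varrho_{1/j}\).
Their gradients are uniformly bounded on \(\overline B_{1/4}\) by Lemma~\ref{lem:lip}.
Lemma~\ref{lem:coarse}, rescaled to that ball, shows that for large \(j\) they have property \(H^*(M_0,\eta_0,r_0)\).
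Here \(\eta_0=\eta_*/2\) and \(M_0=M_0(n,f_0,f_1,\norm u_{L^\infty})\).

Let \(\omega_*=2^{-n-5}\eta_*\).
Given positive numbers \(\beta_k\), define
\[
 (M_{k+1},\eta_{k+1})=
 \begin{cases}
 \Big(\big(1+C_0(\eta_k+\beta_k)\big)M_k,\ \ \frac14(\eta_k+\beta_k)+2^{n+3}\beta_k\Big)&\text{if }\beta_k\le\omega_*,\\[1mm]
 \big(NM_k,\ \eta_*/2\big)&\text{if }\beta_k>\omega_* .
 \end{cases}
\]
By induction \(\eta_k\le\eta_*/2\).
In both cases,
\[
 \eta_{k+1}\le\frac{\eta_k}4+C\beta_k,\qquad \log\frac{M_{k+1}}{M_k}\le C(\eta_k+\beta_k).
\]
Summing these inequalities gives
\begin{equation}
 \sup_kM_k\le CM_0\exp\Big(C\sum_k\beta_k\Big).
\label{eq:Mk}
\end{equation}

Assume first that \(\mathbf W(0)<\infty\), and take \(\beta_k=4^{n-1}\omega(0,4r_k)+2^{-k}\).
Since \(\omega(0,r)\le2^{n-1}\omega(0,r')\) for \(r\le r'\le2r\), we have \(\sum\beta_k\le C\mathbf W(0)+2\).
Mollify a near minimizer in \eqref{eq:omega} on \(B_{4r_k}\).
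For large \(j\) this gives a smooth \(\phi\) with
\[
 \norm{f^{(j)}-\phi}_{L^\infty(B_{2r_k})}+r_k^{1-n}\int_{B_{2r_k}}|D\phi|\le\beta_k .
\]
We use Proposition~\ref{prop:step}(b) with \(\omega=\beta_k\) and \(\eta=\eta_k+\beta_k\) when \(\beta_k\le\omega_*\), and part (a) otherwise.
By induction on \(k\), the solution \(u^{(j)}\) has property \(H(M_k,\eta_k,r_k)\) for all large \(j\), depending on \(k\).
By Lemma~\ref{lem:average}, it is then within \(CM_kr_k^2\) of an affine function on \(B_{r_k}\).
Letting \(j\to\infty\) and using \eqref{eq:Mk} proves the first assertion.

Now assume \eqref{eq:mean}, with \(p\ge n\).
Let \(c_k=f_{B_{4r_k}}\) and \(\tau_k=2\omega_p(0,4r_k)+2^{-k}\).
Since \(\omega_p(0,r)\le4\omega_p(0,r')\) for \(r\le r'\le2r\), we have \(\sum\tau_k\le C\eps_0p+2\).
For large \(j\), the \(L^p\) average of \(f^{(j)}-c_k\) over \(B_{2r_k}\) is at most \(\tau_k\).
A smooth truncation gives a function \(\tilde f\) between \(c_k\) and \(f^{(j)}\), such that \(|\tilde f-c_k|\le3\tau_k\), and \(\tilde f=f^{(j)}\) wherever \(|f^{(j)}-c_k|\le2\tau_k\).
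Then
\[
 \avg{B_{2r_k}}|f^{(j)}-\tilde f|^n\le(2\tau_k)^{n-p}\tau_k^p=2^{n-p}\tau_k^n .
\]
Let \(v\) be the smooth solution in \(B_{2r_k}\) with right side \(\tilde f\) and the boundary values of \(u^{(j)}\).
By \eqref{eq:stability}, there is a universal \(C_4\ge3\) such that
\[
 2\sup|u^{(j)}-v|\le2^{-p/n}\beta_kr_k^2,\qquad \beta_k:=C_4\tau_k .
\]
Define \(M_k\) and \(\eta_k\) from these \(\beta_k\).
By \eqref{eq:Mk}, \(M_k\le CM_0e^{C\eps_0p}\le2^{p/n}\) for all \(k\), if \(\eps_0\) is small and \(p_0\) is large.
The chord defects of \(u^{(j)}\) and \(v\) therefore differ by at most \(\beta_kr_k^2/M_k\).

Suppose that \(u^{(j)}\) has property \(H^*(M_k,\eta_k,r_k)\) and that \(\beta_k\le\omega_*\).
Then \(v\) has property \(H^*(M_k,\eta_k+\beta_k,r_k)\).
Apply Proposition~\ref{prop:step}(b) to \(v\) with \(\phi=c_k\), and use \(r_k^2/M_k\le8r_{k+1}^2/M_{k+1}\) to return to \(u^{(j)}\).
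This shows that \(u^{(j)}\) has property \(H^*(M_{k+1},\eta_{k+1},r_{k+1})\).
If \(\beta_k>\omega_*\), part (a) gives the same conclusion.
We finish as before.
\end{proof}

\subsection{The second-order expansion}

The next argument is the perturbation method of Caffarelli \cite{Caf89} in the form given by Wang \cite{Wang06}.
The \(L^1\) estimate in \eqref{eq:stability} lets us run it with \(L^1\) oscillations.
Put
\[
 a_k=\omega_1(0,r_k),\qquad b_k=\omega_n(0,r_k)\le Ca_k^{1/n}.
\]

\begin{proposition}\label{prop:expansion}
Assume \eqref{eq:growth} and \(\sum a_k<\infty\).
Then there are a quadratic polynomial \(P\) and a constant \(C'=C'(n,f_0,f_1,K)\) such that
\begin{equation}
 \sup_{B_{r_{k+3}}}|u-P|\le C'r_k^2\Big(b_k+2^{-k}+\sum_{i\ge0}\min\{1,2^{i-k}\}\,a_i\Big)
\label{eq:expansion}
\end{equation}
for all \(k\).
In particular, \(u\) is twice differentiable at \(0\) and \(|D^2u(0)|\le C(n)K\).
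\end{proposition}

\begin{proof}
Let \(v_k\) be the solution in \(B_{r_k}\) with constant right side \(f_{B_{r_k}}\) and the boundary values of \(u\).
By \eqref{eq:stability},
\begin{equation}
 \sup_{B_{r_k}}|u-v_k|\le Cb_kr_k^2,\qquad \avg{B_{r_k}}|u-v_k|\le Ca_kr_k^2 .
\label{eq:vk}
\end{equation}
So \(v_k\) is within \((K+C)r_k^2\) of an affine function.
Smooth solutions with constant right side have an interior Hessian bound in terms of their \(L^\infty\) norm.
This is the theorem of \cite{LW}, and it also follows from Proposition~\ref{prop:growth}.
Together with the Evans--Krylov and Schauder estimates and Lemma~\ref{lem:stability}, it gives
\[
 |D^iv_k|\le C'r_k^{2-i}\quad\text{in }B_{r_{k+1}},\qquad i=2,3,4 .
\]
In \(B_{r_{k+2}}\) we have
\[
 \big\langle S\big(\tfrac12D^2v_k+\tfrac12D^2v_{k+1}\big),\,D^2(v_k-v_{k+1})\big\rangle=f_{B_{r_k}}-f_{B_{r_{k+1}}}.
\]
After rescaling, this is a uniformly elliptic linear equation with coefficients bounded in \(C^2\), and its right side is a constant of size at most \(Ca_k\).
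Since \(a_{k+1}\le Ca_k\), the second bound in \eqref{eq:vk}, the local maximum principle \cite[Theorem~9.20]{GT}, and the Schauder estimates give
\[
 |D^i(v_k-v_{k+1})|\le C'a_kr_k^{2-i}\quad\text{in }B_{r_{k+3}},\qquad 0\le i\le3 .
\]
Hence the quadratic Taylor polynomials \(P_k\) of \(v_k\) at \(0\) converge to some \(P\), and in \(B_{r_{k+3}}\)
\[
 |P_k-P|\le C'r_k^2\sum_{i\ge k}a_i,\qquad
 |v_k-P_k|\le C'r_k^3\Big(1+\sum_{i<k}\frac{a_i}{r_i}\Big).
\]
Adding the first bound in \eqref{eq:vk} proves \eqref{eq:expansion}, whose right side is \(o(r_k^2)\).
Comparison with \eqref{eq:growth} as \(k\to\infty\) bounds \(D^2P\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Poincar\'e inequality gives \(a_k\le C\omega(0,r_k)\), so \(\sum a_k<\infty\).
Propositions~\ref{prop:growth} and~\ref{prop:expansion} give the twice differentiability and \eqref{eq:main}.
For (i), take \(\phi=f\) in \eqref{eq:omega} and use Fubini's theorem:
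\[
 \mathbf W(x)\le\int_0^1\frac{|Df|(B_r(x))}{r^n}\,dr\le\frac1{n-1}\int_{B_1(x)}\frac{d|Df|(y)}{|x-y|^{n-1}} .
\]
In (ii), the choice \(\phi=f(x)\) gives \(\mathbf W(x)\le K/\alpha\), and \(a_k\le b_k\le2Kr_k^\alpha\).
So \eqref{eq:expansion} is the required estimate for \(|y-x|<r_3\).
The case \(k=0\) also bounds the coefficients of \(P_x\), which covers the remaining \(y\).
\end{proof}

The same propositions give a criterion for \(C^2\) regularity.
Suppose that, for all \(x\) in an open set, \eqref{eq:growth} holds at \(x\) with a common constant, and that \(\sum_k\omega_1(x,r_k)\) converges uniformly in \(x\).
Then \eqref{eq:expansion} gives \(u(y)-P_x(y)=o(|y-x|^2)\) uniformly in \(x\).
Comparing \(P_x\) and \(P_{x'}\) on \(B_{|x-x'|}(x)\) shows that \(u\) is of class \(C^2\) in that set.

\begin{proof}[Proof of Corollary~\ref{cor:sobolev}]
The assertions are local, so we may assume that \(u\) is bounded and prove them in \(B_1\).
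The Riesz potential of order one of a compactly supported \(L^q\) function is finite outside a set of zero \(q\)-capacity, and such sets have dimension at most \(n-q\) \cite[Chapters~2 and~5]{AH}.
This gives (a).

For (b), approximate \(u\) on \(B_{3/2}\) by smooth solutions with mollified right sides, and apply a rescaled form of \eqref{eq:riesz} to them.
If \(U\) is the Riesz potential of a function with bounded \(L^n(B_{3/2})\) norm, Trudinger's inequality \cite[Lemma~7.13]{GT} bounds \(\int_{B_1}e^{\lambda U}\) for every \(\lambda>0\).
So the approximations are bounded in \(W^{2,p}(B_1)\) for each \(p<\infty\).

For (c), let \(|Df|^*\) be the decreasing rearrangement of \(|Df|\).
Then
\[
 \sup_{x\in B_1}\int_{B_\rho(x)}\frac{|Df(y)|}{|x-y|^{n-1}}\,dy
 \le C\int_0^{|B_\rho|}t^{1/n}|Df|^*(t)\,\frac{dt}t .
\]
The right side is finite for \(\rho=1\) and tends to zero with \(\rho\).
The criterion above applies.
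\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
Since \(\omega_1\le\omega_p\), the first assertion follows from Propositions~\ref{prop:growth} and~\ref{prop:expansion}.
For the second, the John--Nirenberg inequality gives \(\omega_p(x,r)\le Cp\,\vartheta(Cr)\) for \(x\in B_1\) and small \(r\).
Thus, for small \(\rho\),
\[
 \int_0^1\omega_p(x,r)\,\frac{dr}r\le Cp\int_0^{C\rho}\vartheta(r)\,\frac{dr}r+f_1\log\frac1\rho .
\]
Choosing \(\rho\) small and then \(p\) large, we obtain \eqref{eq:mean} with the same \(p\) at every \(x\in B_1\).
The criterion gives \(u\in C^2(B_1)\), and rescaling gives \(u\in C^2(B_2)\).
\end{proof}

\subsection{Sharpness}
\label{sec:sharp}

Let \(n\ge2\) again.
The first example is due to Wang \cite{Wang95}.

\begin{proposition}\label{prop:example}
There is a bounded convex solution in \(B_2\), with \(\frac13\le f\le36\) and \(f\in BV(B_2)\), that has the following properties.
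\begin{enumerate}
\item[(i)] For \(0<t<\frac12\), the integral in \eqref{eq:riesz} at \(te_2\) is at most \(C\log(1/t)\), while \(|D^2u(te_2)|\ge\frac89t^{-2/3}\).
\item[(ii)] For all \(p\ge1\) and \(r\le1\), \(\omega_p(0,r)\le Cr^{4/(3p)}\). Hence \(\int_0^1\omega_p(0,r)\,dr/r\le Cp\). However, \(u\) is not twice differentiable at \(0\).
\end{enumerate}
\end{proposition}

\begin{proof}
Let \(u=0\) where \(x_1=x_2=0\), and elsewhere set
\[
 u=\begin{cases}
 x_1^4+\frac32x_1^{-2}x_2^2,&|x_2|\le|x_1|^3,\\[1mm]
 \frac12x_1^2|x_2|^{2/3}+2|x_2|^{4/3},&|x_2|\ge|x_1|^3,
 \end{cases}
 \qquad
 f=\begin{cases}
 36-9x_1^{-6}x_2^2,&|x_2|<|x_1|^3,\\[1mm]
 \frac89-\frac59x_1^2|x_2|^{-2/3},&|x_2|>|x_1|^3.
 \end{cases}
\]
In the \((x_1,x_2)\)-plane, \(u\) is \(C^1\), and it is locally \(C^{1,1}\) away from the origin.
In each region its Hessian is positive definite with determinant \(f\).
So \(u\) is a convex Aleksandrov solution in the plane, and hence a solution of \eqref{eq:pde} in \(\mathbb R^n\).

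The variation of \(f\) on lines parallel to the coordinate axes is uniformly bounded.
Thus \(|Df|(B_r(x))\le Cr^{n-1}\) for every ball.
Also \(|Df|\le C\) in \(B_{t/2}(te_2)\).
These two facts bound the potential in (i).
Next,
\[
 |f-\tfrac89|\le36\min\{1,\,x_1^2|x_2|^{-2/3}\},
\]
and the mean of \(x_1^2|x_2|^{-2/3}\) over \(B_r\) is \(Cr^{4/3}\).
This bounds \(\omega_p(0,r)\).
The remaining assertions follow from \(u(te_2)=2|t|^{4/3}\).
\end{proof}

\begin{proposition}\label{prop:capacity}
Let \(1<q\le n\), and let \(E\subset B_2\) have zero \(q\)-capacity.
There is \(f\in W^{1,q}(B_2)\), with \(1\le f\le3\), such that no solution of \eqref{eq:pde} is twice differentiable at any point of \(E\).
\end{proposition}

\begin{proof}
There is a compactly supported \(h\ge0\) in \(L^q\) whose potential \(U=|x|^{1-n}*h\) is infinite on \(E\) \cite[Chapter~2]{AH}.
The function \(U\) is lower semicontinuous and lies in \(W^{1,q}_{\rm loc}\).
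Like \(|x|^{1-n}\), it is a Muckenhoupt \(A_1\) weight, so \(\log(3+U)\in BMO\).
Put
\[
 G=\log\log(3+U),\qquad f=2+\sin G\in W^{1,q}(B_2).
\]
Let \(x\in E\).
As \(r\to0\) we have \(\inf_{B_r(x)}U\to\infty\).
Hence the mean oscillation of \(G\) on \(B_r(x)\) tends to zero, while \(G_{B_r(x)}\) tends continuously to infinity.
It follows that \(f_{B_r(x)}=2+\sin G_{B_r(x)}+o(1)\) has no limit.

If a solution \(u\) were twice differentiable at \(x\), its quadratic rescalings at \(x\), with the affine part removed, would converge locally uniformly to a quadratic polynomial.
Weak continuity of the Hessian measure would then force \(f_{B_r(x)}\to\sigma_2(D^2u(x))\), a contradiction.
\end{proof}

\end{document}
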